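\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\di}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\sr}{\sum\nolimits_{\rho}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}

\begin{document}

\title{Internal waves: fully localized solitary gravity waves in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Internal waves travel along the interface between two fluids of different densities. We show that in three dimensions, between horizontal walls and without surface tension, there are solitary waves of finite energy which decay in every direction. They occur for every angle between the currents of the two fluids except $0$ and $\pi$, where Rellich's identity excludes them, and we determine exactly the currents at which they bifurcate from the flat interface.
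\end{abstract}

\section{Introduction}

Two incompressible and inviscid fluids, with constant positive densities $\rho_1\neq\rho_2$, fill the region $\{(x,z)\in\R^2\times\R:\ -d_1<z<d_2\}$. The lower one occupies a domain $D^1$, the upper one a domain $D^2$, and they meet along a surface $S$. There is gravity $g>0$ but no surface tension. An observer who moves with a wave of permanent form sees velocities $v^j$ and pressures $p^j$ satisfying
$$
\rho_j(v^j\cdot\nabla)v^j=-\nabla p^j-(0,0,\rho_jg),\qquad \di v^j=0\qquad\text{in }D^j.
$$
The velocities are tangent to $S$ and to the walls, and $p^1=p^2$ on $S$. We take each flow to be irrotational, so that $S$ is a vortex sheet.

The wave is a fully localized solitary wave if, in all horizontal directions, $S$ approaches the plane $z=0$ and $v^j$ approaches a constant horizontal vector $U^j$, the current of that layer. For a wave moving with velocity $c$ through fluids at rest, $U^1=U^2=-c$. In general the shear $U^1-U^2$ is a property of the medium, and changing the velocity of the wave adds the same vector to both currents.

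For a single fluid, fully localized waves have been constructed with the help of surface tension \cite{GS,BGSW,BGW,Gui}. Without it, Craig \cite{Craig} excluded waves of elevation and of depression, further restrictions were found in \cite{Hur,Wheeler}, and Lokharu and Nilsson \cite{LN} have very recently proved nonexistence. This agrees with the Kadomtsev--Petviashvili models: strong surface tension leads to KP-I, which has localized travelling waves (lumps), while gravity alone leads to KP-II, which has none \cite{dBS}. For two fluids there is an extensive theory of planar solitary waves (see \cite{AT}), but little is known in three dimensions (see \cite{CFWW}). The waves of \cite{Nilsson,Seth} require interfacial tension and are periodic in at least one direction. As far as we know, it has been an open question whether two fluids can carry a fully localized gravity wave.

In this paper we answer that question, and the answer differs from the one for a single fluid. We prove three things.

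First, a nontrivial wave of finite energy can exist only if $\rho_1>\rho_2$ and the currents are not parallel. This holds at any amplitude, for finite or infinite depths, and for interfaces which may overhang. In particular two fluids at rest carry no such wave.

Second, for any $\rho_1>\rho_2$, any finite depths and any angle in $(0,\pi)$, there are currents forming that angle which do carry a fully localized wave, with a real analytic interface. To our knowledge these are the first three-dimensional solitary gravity waves of finite energy in a flow which is irrotational in each layer.

Third, such waves bifurcate from the flat interface at $(U^1,U^2)$ if and only if $g(\rho_1-\rho_2)$ is the smaller eigenvalue of the matrix
\begin{equation}\label{M}
M=\frac{\rho_1}{d_1}\,U^1\otimes U^1+\frac{\rho_2}{d_2}\,U^2\otimes U^2 .
\end{equation}
Consequently the sharp threshold of the shear for the existence of small waves is
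\begin{equation}\label{Vstar}
V_*=\Big(g(\rho_1-\rho_2)\Big(\frac{d_1}{\rho_1}+\frac{d_2}{\rho_2}\Big)\Big)^{1/2}.
\end{equation}

Our starting point is the work of A. C\'ordoba, D. C\'ordoba and F. Gancedo \cite{CCG} on the Muskat problem. To bound the inverse of the double layer operator on an interface which need not be a graph, they apply Rellich's identity in both fluids and compare the two sides, in the tradition of \cite{Verchota}. In their argument the interior term of the identity is an error. For a steady wave the continuity of the pressure reduces the two boundary terms to the potential energy, and it is the interior term which carries the information. For a suitable linear vector field it has a sign when the currents are parallel. The loss of that sign for crossed currents shows where to look for waves.

Section 2 fixes the equations and the class of solutions, and section 3 describes the relevant currents. The theorems are stated in section 4, together with the plan of their proofs. Section 5 is devoted to Rellich's identity and to nonexistence. In section 6 we express the velocity in terms of the interface, with bounds that survive an anisotropic change of scale. The waves are constructed in section 7, and in section 8 we show that there are no other bifurcation points.

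Several ideas come from elsewhere. Anisotropic dilations were used for KP-II by de Bouard and Saut \cite{dBS}, and we claim no priority for the one-fluid case of our nonexistence theorem, for which see \cite{LN}. The construction depends on the nondegeneracy of the lump, proved by Liu and Wei \cite{LW}. Continuation of the lump has been carried out for capillary waves in \cite{Gui,GW}, and the norm convergence of rescaled multipliers is a device of Friesecke and Pego \cite{FP}. At the end of section 8 we use Gravejat's idea \cite{Gravejat} of approaching zero frequency along the zeros of the symbol.

Let us also say what is not proved. For crossed currents we do not classify large waves, nor do we decide the case of infinite depth. No stability is claimed: every sheared vortex sheet without surface tension is Kelvin--Helmholtz unstable, and $V_*$ is the shear at which that instability reaches the longest waves.

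\section{The steady equations}

Vectors of $\R^2$ are identified with horizontal vectors of $\R^3$, and a prime denotes the horizontal part of a vector. We allow $d_j\in(0,\infty]$ and write
$$
v^j=U^j+u^j,\qquad u^j=\nabla\phi^j,\qquad b^j=U^j\cdot u^j+\tfrac12|u^j|^2,\qquad \sigma=g(\rho_1-\rho_2)\neq0 .
$$
Bernoulli's law gives $p^j=-\rho_j(b^j+gz)$, with the constants of the undisturbed state. If $\nu$ is the unit normal, the problem becomes
\begin{gather}
\Delta\phi^j=0\ \text{ in }D^j,\qquad v^j\cdot\nu=0\ \text{ on }\partial D^j,\label{kin}\\
\rho_1b^1-\rho_2b^2+\sigma z=0\ \text{ on }S.\label{ber}
\end{gather}
The one-fluid problem is the case in which the upper velocity vanishes identically.

By a \emph{solitary wave} we mean a solution of \eqref{kin}--\eqref{ber} with the following properties.

a) $S$ is a properly embedded $C^1$ surface which separates the fluid region into the two connected open sets $D^1$ and $D^2$. It lies in a slab $z_-<z<z_+$, with $-d_1<z_-<0<z_+<d_2$, and for some $R_0$ its part over $|x|>R_0$ is a graph.

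b) $\phi^j\in C^1(\overline{D^j})$.

c) The energy is finite: $u^j\in L^2(D^j)$ and
$$
W=\int_{z_-<z<z_+}z\,(\one_{D^1}-\one_{z<0})\,dx\,dz<\infty .
$$
The last integrand is nonnegative, and $W=0$ only if $S=\{z=0\}$. The bounded function
$$
\eta(x)=\int_{z_-}^{z_+}(\one_{D^1}-\one_{z<0})\,dz
$$
is the height of $S$ wherever $S$ is a graph, so $\eta\in L^2(\R^2)$. If all of $S$ is a graph, then $2W=\int\eta^2$. The wave is \emph{trivial} if $S$ is flat and both $u^j$ vanish.

We often omit the index of the layer. Then $\sr$ denotes the sum of the values of an expression for the two layers, with weights $\rho_1$ and $\rho_2$. The unitary Fourier transform in $x$ is written $\hat f(k)$, we put $\jk=(1+|k|^2)^{1/2}$, and a Fourier multiplier is denoted by its symbol.

\section{Crossed currents: choosing the parameters}

In this section the depths are finite and $\sigma>0$. As we shall see in section 6, the linearization at the flat interface has the symbol
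\begin{equation}\label{m}
m(k)=\sr\frac{(U\cdot k)^2}{|k|\tanh(d|k|)}-\sigma=\frac{k\cdot Mk}{|k|^2}-\sigma+r(k),
\end{equation}
where
$$
r(k)=\sr d\,(U\cdot k)^2\kappa(d|k|),\qquad \kappa(t)=\frac{\coth t}{t}-\frac1{t^2}.
$$
The function $\kappa$ is smooth and positive, $\kappa(0)=1/3$, and $t\kappa(t)\to1$ at infinity. Therefore
\begin{equation}\label{r}
r(k)\simeq k\cdot Mk/\jk,
\end{equation}
with constants depending only on the depths. For parallel currents $M$ is singular. For crossed currents it is positive definite, and $m$ is elliptic of order one at high frequencies.

Let $\lambda_-\leq\lambda_+$ be the eigenvalues of $M$ and $\beta=\lambda_+-\lambda_-$. When $\beta>0$ we take a unit eigenvector $e$ for $\lambda_-$ and define
$$
\alpha=\frac13\sr d\,(U\cdot e)^2,\qquad
\gamma=\frac32\Big(\frac{\rho_1(U^1\cdot e)^2}{d_1^2}-\frac{\rho_2(U^2\cdot e)^2}{d_2^2}\Big).
$$
Note that $3\alpha\geq\lambda_-\min(d_1,d_2)^2$. We call a pair of currents \emph{critical} if $\lambda_-=\sigma$, \emph{supercritical} if $\lambda_->\sigma$, and \emph{nondegenerate} if $\beta>0$ and $\gamma\neq0$. A critical pair becomes supercritical when it is multiplied by a factor larger than one.

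\begin{lemma}\label{param}
i) The nondegenerate critical pairs are dense among the critical pairs.

ii) Every $\vartheta\in(0,\pi)$ is the angle of a nondegenerate critical pair.

iii) Every critical pair satisfies $|U^1-U^2|\geq V_*$. If $|V|>V_*$, there are supercritical pairs with $U^1-U^2=V$ converging to a nondegenerate critical pair.
\end{lemma}

Proof: Apply the singular value decomposition to the matrix with columns $\sqrt{\rho_j/d_j}\,U^j$. Up to an isometry of the plane, the pairs with eigenvalues $0<\lambda_-\leq\lambda_+$ are
\begin{align*}
\sqrt{\rho_1/d_1}\,U^1&=\big(\sqrt{\lambda_-}\cos t,\,-\sqrt{\lambda_+}\sin t\big),\\
\sqrt{\rho_2/d_2}\,U^2&=\big(\sqrt{\lambda_-}\sin t,\,\sqrt{\lambda_+}\cos t\big),\qquad t\in\R.
\end{align*}
If $t_0$ is the argument of the vector $(\sqrt{d_1/\rho_1},\sqrt{d_2/\rho_2})$, then
$$
\gamma=\frac{3\lambda_-}{2}\Big(\frac{\cos^2t}{d_1}-\frac{\sin^2t}{d_2}\Big),\qquad
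\cot\vartheta=-\frac{\beta\sin t\cos t}{\sqrt{\lambda_-\lambda_+}},
$$
$$
|U^1-U^2|^2=\frac{V_*^2}{\sigma}\big(\lambda_-+\beta\sin^2(t+t_0)\big).
$$
For i) we move $t$ and $\lambda_+$ slightly. For ii) we take $t=0$ and any $\lambda_+>\sigma$ if $\vartheta=\pi/2$. Otherwise we fix $t$ with $\gamma\neq0$ and $\sin t\cos t\cot\vartheta<0$, and use that $(\lambda_+-\sigma)/\sqrt{\sigma\lambda_+}$ takes every positive value.

The first part of iii) follows from the last formula. For the second, fix $t$ with $\gamma\sin(t+t_0)\neq0$. For $\lambda_-$ near $\sigma$, the condition $|U^1-U^2|=|V|$ determines $\beta>0$ continuously, and a rotation gives the shear the direction of $V$. q.e.d.

\medskip

If $e=e_1$ and $\lambda_-=\sigma+\ep^2$, then for long waves close to the direction $e_1$ we have $m\approx\ep^2+\alpha k_1^2+\beta k_2^2/k_1^2$. Since $\alpha$ and $\beta$ are both positive, this is the symbol of KP-I. The lump
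$$
Q(y)=4\,\frac{3-y_1^2+y_2^2}{(3+y_1^2+y_2^2)^2}
$$
solves the normalized equation
\begin{equation}\label{KP}
\partial_1^2(\partial_1^2Q-Q+3Q^2)-\partial_2^2Q=0 .
\end{equation}

\section{Main results and outline of the proof}

\begin{thm}\label{non}
Let $d_1,d_2\in(0,\infty]$. If there is a nontrivial solitary wave, then $\rho_1>\rho_2$ and the currents $U^1$, $U^2$ are linearly independent.
\end{thm}

\begin{thm}\label{ex}
Let the depths be finite, $\rho_1>\rho_2$ and $N>1$. There is $\ep_0>0$ such that every pair of currents with
$$
|U^1|,|U^2|\leq N,\qquad \beta,|\gamma|\geq 1/N,\qquad \lambda_-=\sigma+\ep^2,\quad 0<\ep<\ep_0,
$$
carries a nontrivial solitary wave. Its interface is the graph of an even, real analytic function $\eta$, and $\eta$ and the $u^j$ tend to zero as $|x|\to\infty$. Moreover $\|\eta\|_{H^s}\leq C_s\ep^{1/2}$ for every $s$, and in coordinates with $e=e_1$
\begin{equation}\label{profile}
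\eta(x)=\frac{3\ep^2}{\gamma}\Big[Q\Big(\frac{\ep x_1}{\sqrt\alpha},\frac{\ep^2x_2}{\sqrt{\alpha\beta}}\Big)+o(1)\Big]
\end{equation}
as $\ep\to0$, uniformly in $x$ and in the currents.
\end{thm}

Here and below, even means $\eta(-x)=\eta(x)$. We say that a pair of currents is a \emph{bifurcation point} if it is the limit of pairs carrying nontrivial solitary waves $S_n=\{z=\eta_n(x)\}$ with $\|\eta_n\|_{H^6}\to0$.

\begin{thm}\label{bif}
Let the depths be finite and $\rho_1>\rho_2$. A pair of currents is a bifurcation point if and only if $\lambda_-=\sigma$.
\end{thm}

Combining the three theorems with lemma \ref{param} we obtain:

\begin{cor}
Let the depths be finite.

i) There is a nontrivial solitary wave whose currents form a prescribed angle $\vartheta\in[0,\pi]$ if and only if $\rho_1>\rho_2$ and $0<\vartheta<\pi$.

ii) Let $\rho_1>\rho_2$ and prescribe the shear $U^1-U^2=V$. A sequence of nontrivial graph solitary waves with bounded currents and $\|\eta_n\|_{H^6}\to0$ exists if $|V|>V_*$, and does not exist if $|V|<V_*$.
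\end{cor}

The proofs are organized as follows.

1) We apply Rellich's identity in both fluids with a linear field $Lx$. If $LU^j=\tau_jU^j$, the terms which are linear in the velocity can be evaluated, and we get
$$
\sr\int_D\Big[u'\cdot Lu'+\big(\tfrac12\tr L-\tau\big)|u|^2\Big]=\sigma W\tr L .
$$
The choices $L=I$ and $L=\diag(1,-1)$ give theorem \ref{non}.

2) For a small graph we solve \eqref{kin} by inverting an operator $I+\PP B$. Then \eqref{ber} becomes a scalar equation $m\eta=\NN(\eta)$, in which $\NN$ loses one derivative.

3) For supercritical currents $1/m$ recovers that derivative. After rescaling, the equation and its linearization converge in norm to those of KP-I, and a contraction near $Q$ gives theorem \ref{ex}.

4) When $\lambda_-$ stays away from $\sigma$, further uses of Rellich's identity bound a quadratic norm of a small wave by a cubic integral. That integral turns out to be of smaller order, which gives theorem \ref{bif}.

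\section{Rellich's identity on both sides of the interface}

We need the identity of \cite[Lemma 5.2]{CCG} in the presence of a current, and with its interior term written out.

\begin{lemma}\label{rellich}
Let $u$ be the gradient of a harmonic function, $U$ a constant vector, $v=U+u$ and $b=U\cdot u+\frac12|u|^2$. For every smooth field $h$,
$$
\di\big((h\cdot u)v-bh\big)=u\cdot(u\cdot\nabla)h-\tfrac12|u|^2\di h+u\cdot\omega,
$$
where $\omega=(U\cdot\nabla)h-U\di h$ is divergence free.
\end{lemma}

Proof: Use $\di v=0$ and $(v\cdot\nabla)u=\nabla b$. q.e.d.

\medskip

Consider a solitary wave and a horizontal field $h\in C_c^\infty(\R^2;\R^2)$ independent of $z$. On a horizontal plane contained in $D$ the integral of $u\cdot\omega$ vanishes. We shall therefore understand $\int_Du\cdot\omega$ as an integral over $D\cap\{z_-<z<z_+\}$.

Integrate the identity over each layer. A wall contributes nothing. In an infinite layer the flux $\int(h\cdot u)u_3\,dx$ tends to zero along a sequence of planes going to infinity, because $u\in L^2$. If $\nu$ points out of $D^1$, then by \eqref{ber} the weighted sum of the two contributions of $S$ is
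$$
-\int_S(\rho_1b^1-\rho_2b^2)\,h\cdot\nu=\sigma\int_Sz\,h\cdot\nu .
$$
The divergence theorem and $\int\di h\,dx=0$ now give
\begin{equation}\label{two}
\begin{split}
\sr\int_D\Big[u\cdot(u\cdot\nabla)h&-\tfrac12|u|^2\di h+u\cdot\omega\Big]\\
&=\sigma\int_{z_-<z<z_+}z(\one_{D^1}-\one_{z<0})\di h .
\end{split}
\end{equation}

We want to let $h$ tend to a linear field. The difficulty is the term $u\cdot\omega$, since $u$ need not be integrable. It is overcome by a cut-off which is very long in the direction of the current. Fix $\chi\in C_c^\infty(-2,2)$ equal to one on $[-1,1]$, and put
$$
\Theta_R(x)=x_2\,\chi(x_2/R)\,\chi(x_1/R^4),\qquad \omega_R=(\partial_2\Theta_R,-\partial_1\Theta_R).
$$
The support of $\Theta_R$ has area $O(R^5)$. As $R\to\infty$ we have $\nabla\Theta_R\to e_2$ pointwise and boundedly, and
\begin{equation}\label{cut}
\|\partial_1\Theta_R\|_{L^2}+\|\partial_1\partial_2\Theta_R\|_{L^2}+\|\nabla\partial_2\Theta_R\|_{L^\infty}\to0 .
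\end{equation}

\begin{lemma}\label{mom}
Let $S$ satisfy a), with $W<\infty$, and let $D$ be one of the layers. Suppose that $\phi\in C^1(\overline D)$ solves \eqref{kin} with $U=U_1e_1$ and $u\in L^2(D)$. Then
$$
\lim_{R\to\infty}U_1\int_Du\cdot\omega_R=-\int_D|u|^2 .
$$
In particular $u=0$ if $U=0$.
\end{lemma}

Proof: By reflection we may take $D=D^1$. For continuous, piecewise $C^1$ functions $F$ with bounded support in $\overline D$ we have
\begin{equation}\label{weak}
\int_D(U+u)\cdot\nabla F=0 .
\end{equation}
Choose $z_0\in(-d_1,z_-)$ such that $f=\phi(\cdot,z_0)$ has $\nabla f\in L^2(\R^2)$. Let $D_+$ and $D_-$ be the parts of $D$ above and below that level. We decompose
$$
\phi=\tilde\phi+\psi,\qquad \tilde\phi(x,z)=\phi(x,\min(z,z_0)).
$$
Then $\psi=0$ in $D_-$ and $\nabla\psi\in L^2(D_+)$. Also $\psi\in L^2(D_+)$: it is bounded over $|x|\leq R_0$, and elsewhere Poincar\'e's inequality applies on vertical segments.

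Let us treat $\tilde\phi$ first. The vertical section of $D_+$ over $x$ has length $\eta(x)-z_0$. Hence, if $F$ equals a function $F_0(x)$ in $D_+$, \eqref{weak} reads
$$
\int_Du\cdot\nabla F+U_1\int_{\R^2}\eta\,\partial_1F_0=0 .
$$
Take $F=\chi_n(\tilde\phi-c_n)$, where $c_n$ is the mean of $f$ on $A_n=\{n<|x|<2n\}$, and
$$
\chi_n=\chi(|x|/n)\ \text{ if }d_1<\infty,\qquad
\chi_n=\chi\big(|(x,\min(z-z_0,0))|/n\big)\ \text{ if }d_1=\infty .
$$
We claim that $(\tilde\phi-c_n)\nabla\chi_n\to0$ in $L^2$ of the plane $z=z_0$ and in $L^2(D)$. On the plane and in $D_+$ this follows from $\|f-c_n\|_{L^2(A_n)}\leq Cn\|\nabla f\|_{L^2(A_n)}$. If $d_1<\infty$ it follows in $D_-$ as well, since $\phi-f\in L^2(D_-)$. If $d_1=\infty$, let $B_n\subset D_-$ be the half shell with flat face $A_n$. Poincar\'e's inequality for functions with mean zero on that face gives, by scaling, $\|\phi-c_n\|_{L^2(B_n)}\leq Cn\|u\|_{L^2(B_n)}$. This proves the claim, and therefore $U_1\int\eta\,\partial_1f=-\int_Du\cdot\nabla\tilde\phi$. Since $\di\omega_R=0$, dominated convergence gives
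\begin{equation}\label{part1}
U_1\int_{D_+}\nabla\tilde\phi\cdot\omega_R=U_1\int_{\R^2}\eta\,\nabla f\cdot\omega_R\longrightarrow-\int_Du\cdot\nabla\tilde\phi .
\end{equation}

Next take $F=\psi\,\partial_2\Theta_R$ in \eqref{weak}:
$$
\int_{D_+}(U_1\partial_1\psi+u\cdot\nabla\psi)\,\partial_2\Theta_R
=-\int_{D_+}\psi\,(U_1\partial_1\partial_2\Theta_R+u\cdot\nabla\partial_2\Theta_R).
$$
The height of $D_+$ is bounded, so by \eqref{cut} the right side tends to zero, and so does $\int_{D_+}\partial_2\psi\,\partial_1\Theta_R$. Thus $U_1\int_{D_+}\nabla\psi\cdot\omega_R\to-\int_Du\cdot\nabla\psi$. Adding \eqref{part1} finishes the proof. q.e.d.

\begin{prop}\label{virial}
Let $L$ be a real $2\times2$ matrix with $LU^j=\tau_jU^j$ for $j=1,2$. Every solitary wave satisfies
\begin{equation}\label{vir}
\sr\int_D\Big[u'\cdot Lu'+\big(\tfrac12\tr L-\tau\big)|u|^2\Big]=\sigma W\tr L .
\end{equation}
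\end{prop}

Proof: A layer with $U=0$ has $u=0$ and can be ignored. For the other layers $\tau$ depends linearly on $L$. The admissible matrices are spanned by those of the form $Lx=(n\cdot x)a$, $|n|=1$, where each current is either a multiple of $a$ or orthogonal to $n$. Indeed, for independent currents we take $a$ to be one of them and $n$ orthogonal to the other. For currents along $e_1$, not both zero, we take the three upper triangular matrix units. If both currents vanish there is no restriction on $a$ and $n$.

It suffices to consider one such matrix, and after a rotation $n=e_2$. Put $h=\Theta_Ra$ in \eqref{two}. By dominated convergence, it only remains to show in each layer that
$$
\int_Du\cdot\omega\longrightarrow(\tr L-\tau)\int_D|u|^2 .
$$
If $U$ is a multiple of $a$, then $\omega=0$ and $\tau=\tr L$. If $U=U_1e_1$, then $\tau=0$ and $\omega=-(\tr L)U_1\omega_R$, so lemma \ref{mom} applies. q.e.d.

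\medskip

\underline{Proof of Theorem \ref{non}:} The choice $L=I$ gives
\begin{equation}\label{trace}
\sr\int_D|u'|^2=2\sigma W .
\end{equation}
If two components of $u$ vanish in a layer, then $u$ is constant there, being the gradient of a harmonic function on a connected set. As $u\in L^2$, it is then zero. Hence \eqref{trace} shows that the wave is trivial if $\sigma<0$, and also if $W=0$.

If the currents are linearly dependent, we may suppose that both are multiples of $e_1$. With $L=\diag(1,-1)$ and $\tau_1=\tau_2=1$, \eqref{vir} becomes
$$
\sr\int_D\big(2|u_2|^2+|u_3|^2\big)=0 .
$$
So $u=0$ in both layers, and $W=0$ by \eqref{trace}. q.e.d.

\section{Inverting the operator: the velocity in terms of the interface}

From now on the depths are finite and $S$ is a graph. We consider one layer $D=\{-d<z<\eta(x)\}$ with current $U$. The upper layer takes this form after the reflection $z\to-z$, which changes $\eta$ into $-\eta$. That change is understood in every expression attached to the upper layer, including those under $\sr$.

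Two different norms will be needed, so we work with a general one. Let $\varpi(k)$ be an even weight with positive infimum, put $\|f\|_s=\|\jk^s\varpi\hat f\|_{L^2}$, and assume that
\begin{equation}\label{alg}
\|f_1f_2\|_0\leq C_0\|f_1\|_0\|f_2\|_0,\qquad \|\hat f\|_{L^1}\leq C_0\|f\|_0 .
\end{equation}
The constants of this section depend on the weight only through $C_0$, and they are uniform for bounded currents. On $\Sigma=\R^2\times(-d,0)$ we use the space $\Z$ with norm
$$
\|F\|_{\Z}^2=\int_{-d}^0\big(\|F\|_1^2+\|\partial_zF\|_0^2\big)\,dz .
$$
By lemma \ref{A1} in the appendix, $\Z$ is an algebra of bounded continuous functions, whose traces are bounded in $\|\cdot\|_{1/2}$. Define
$$
\sh(k,z)=\frac{\sinh(|k|(z+d))}{\sinh(|k|d)},\qquad \ch(k,z)=\partial_z\sh(k,z),\qquad \hat\zeta=\sh\,\hat\eta .
$$
The same lemma gives $\|\zeta\|_\Z+\|\nabla\zeta\|_\Z\leq C\|\eta\|_{3/2}$.

Let $\PP$ be the orthogonal projection of $L^2(\Sigma)^3$ onto the closure of the gradients of $H^1(\Sigma)$ functions. By lemma \ref{A2} it is bounded on $\Z^3$, and
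\begin{equation}\label{Ptrace}
\widehat{(\PP F)'}(k,0)=\int_{-d}^0\Big(\ch\,\frac{k\,(k\cdot\hat F')}{|k|^2}+ik\,\sh\,\hat F_3\Big)dz .
\end{equation}

If $\|\eta\|_{3/2}$ is small, $\Phi(x,z)=(x,z+\zeta)$ is a $C^1$ diffeomorphism of $\overline\Sigma$ onto $\overline D$. We have $\det(D\Phi)\,D\Phi^{-1}D\Phi^{-T}=I+B$, where $B$ and its linear part $\dot B$ are
$$
B=\begin{pmatrix}\zeta_zI&-\nabla'\zeta\\[2pt]-\nabla'\zeta^T&\dfrac{|\nabla'\zeta|^2-\zeta_z}{1+\zeta_z}\end{pmatrix},\qquad
\dot B=\begin{pmatrix}\zeta_zI&-\nabla'\zeta\\-\nabla'\zeta^T&-\zeta_z\end{pmatrix}.
$$
The field $BU=(\zeta_zU,-U\cdot\nabla'\zeta)$ is linear in $\eta$. Lemma \ref{A2} shows that $\dot w=-\PP(BU)$ is given by
\begin{equation}\label{wdot}
\widehat{\dot w}=(U\cdot k)\Big(-\frac{k\,\ch}{|k|^2},\ i\,\sh\Big)\hat\eta .
\end{equation}
It is the gradient of a harmonic function.

\begin{prop}\label{inv}
There is $c_0>0$ such that for $\|\eta\|_{3/2}\leq c_0$ problem \eqref{kin} has a unique solution $u\in L^2(D)$ with $\phi\in C^1(\overline D)$. It tends to zero as $|x|\to\infty$, and
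\begin{equation}\label{w}
u\circ\Phi=w-\frac{w_3}{1+\zeta_z}\nabla\zeta,\qquad w=(I+\PP B)^{-1}\dot w .
\end{equation}
The function $b(x,\eta(x))$ is the sum of a series $\sum_{n\geq1}\mathcal B_n(\eta,\dots,\eta)$, where $\mathcal B_n$ is symmetric and $n$-linear, with norm at most $C^n$ from $\|\cdot\|_{3/2}$ to $\|\cdot\|_{1/2}$. It is even if $\eta$ is even.
\end{prop}

Proof: Since $\Z$ is an algebra, $B$ is a convergent power series in $\nabla\zeta$, and $\PP B$ has norm at most $C\|\eta\|_{3/2}$ on $\Z^3$. Hence a Neumann series inverts $I+\PP B$. It follows that $w$, $u\circ\Phi$ and $b\circ\Phi$ are power series in $\eta$ with values in $\Z$ and with bounds $C^n$. Taking the trace gives the $\mathcal B_n$.

The field $w=\dot w-\PP(Bw)$ is in the range of $\PP$. Being curl free and continuous, it is the gradient of some $\varphi\in C^1(\overline\Sigma)$, and \eqref{w} says that $u=\nabla(\varphi\circ\Phi^{-1})$. Moreover
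\begin{equation}\label{orth}
\PP\big((I+B)w+BU\big)=0 .
\end{equation}
Thus $(I+B)(U+w)$ is orthogonal to the gradients of functions in $C_c^1(\overline\Sigma)$. As $D\Phi^TU=U$, a change of variables gives \eqref{weak}, which is the weak form of \eqref{kin}. The decay holds for every element of $\Z$. Uniqueness is lemma \ref{mom} applied to a difference of solutions.

Finally, if $\eta$ is even, the class of fields with $F'$ even and $F_3$ odd in $x$ contains $BU$ and is preserved by $B$ and $\PP$. So it contains $w$ and $u\circ\Phi$, and $b$ is even. q.e.d.

\subsection{The equation for the interface}

On the surface we have $w'=u'+u_3\nabla\eta$ and $u_3=(U+u')\cdot\nabla\eta$, where $w$ is evaluated at $z=0$. Therefore
\begin{equation}\label{q}
b=U\cdot w+q,\qquad q=\tfrac12|w'|^2-\tfrac12(1+|\nabla\eta|^2)|u_3|^2 .
\end{equation}
The linear part is $\mathcal B_1\eta=U\cdot\dot w|_{z=0}$, with symbol $-(U\cdot k)^2\coth(d|k|)/|k|$. The rest, for the layer $j$, is
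\begin{equation}\label{Nj}
\NN^j=q-U\cdot\PP(Bw)|_{z=0}.
\end{equation}
With $m$ as in \eqref{m}, condition \eqref{ber} is then equivalent to
\begin{equation}\label{eq}
m\,\eta=\NN(\eta),\qquad \NN=\rho_1\NN^1-\rho_2\NN^2 .
\end{equation}

We need the quadratic part $\NN_2$ of $\NN$ for long waves close to the direction $e_1$. Put
$$
\mu(k)=\min\Big(1,\ |k|+\frac{|k_2|}{|k|}\Big),\qquad
\gamma_1=\frac32\Big(\frac{\rho_1(U^1\cdot e_1)^2}{d_1^2}-\frac{\rho_2(U^2\cdot e_1)^2}{d_2^2}\Big).
$$
We have $0\leq\sh\leq1$, $\ch=1/d+O(|k|)$ and $k\otimes k/|k|^2=e_1\otimes e_1+O(\mu)$. Hence, up to errors $O(\mu\jk)$ which are uniform in $z$, the symbols of the linear quantities are
\begin{equation}\label{long}
\nabla\zeta:\ \frac{e_3}{d},\qquad \dot B:\ \frac1d\diag(1,1,-1),\qquad \dot w:\ -\frac{U_1}{d}e_1,
\end{equation}
and the matrix acting on $\hat F$ in \eqref{Ptrace} is $e_1\otimes e_1/d$. By \eqref{Nj},
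$$
\mathcal B_2(\eta,\eta)=\Big[\tfrac12|\dot w'|^2-\tfrac12|\dot w_3|^2-U\cdot\PP(\dot B\dot w)\Big]_{z=0}.
$$
When the leading symbols are inserted, the three terms give $|U_1|^2/2d^2$, $0$ and $|U_1|^2/d^2$. So $\NN_2$ is a symmetric bilinear Fourier multiplier. Its symbol $\mathsf n$, normalized so that the ordinary product has symbol one, satisfies
\begin{equation}\label{symb}
|\mathsf n(k,l)-\gamma_1|\leq C\big(\mu(k)+\mu(l)+\mu(k+l)\big)\qquad\text{for }|k|,|l|\leq1 .
\end{equation}

\section{In search of the lump}

Here we prove theorem \ref{ex}. We take $e=e_1$, so that $\gamma_1=\gamma$ and
$$
m(k)=\ep^2+\beta\frac{k_2^2}{|k|^2}+r(k),\qquad r(k)\simeq\frac{|k|^2}{\jk}.
$$
The numbers $\alpha$, $\beta$ and $|\gamma|$ are bounded above and below. All constants and limits will be uniform in the currents allowed by the theorem. Introduce the variable $y$ and its dual variable $\xi$:
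$$
y=\Big(\frac{\ep x_1}{\sqrt\alpha},\frac{\ep^2x_2}{\sqrt{\alpha\beta}}\Big),\qquad
k=\Big(\frac{\ep\xi_1}{\sqrt\alpha},\frac{\ep^2\xi_2}{\sqrt{\alpha\beta}}\Big).
$$
Let $\HH$ be the space of real functions of $y$ with norm $\|\langle\xi\rangle^2e^{|\xi|}\mathcal F_yf\|_{L^2(d\xi)}$, and let $\HH_e$ be its even subspace. Its elements are real analytic and vanish at infinity. By lemma \ref{A3}, $\HH$ is an algebra which contains $Q$. The $L^1$ norm of the Fourier transform is invariant under linear changes of variables. Hence the norm of $\HH$, regarded as a norm on functions of $x$, satisfies \eqref{alg} with $C_0$ independent of $\ep$. We take it as $\|\cdot\|_0$.

Substitute $\eta=3\ep^2\gamma^{-1}\jk^{-3/2}f$, with $f$ in a fixed ball of $\HH_e$. For small $\ep$ proposition \ref{inv} applies, and \eqref{eq} becomes
\begin{equation}\label{fix}
f=K_\ep\big(T_\ep(f,f)+R_\ep(f)\big),
\end{equation}
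where
$$
K_\ep=\frac{\ep^2\jk}{m(k)},\qquad
T_\ep(f_1,f_2)=\frac3\gamma\jk^{1/2}\NN_2\big(\jk^{-3/2}f_1,\jk^{-3/2}f_2\big).
$$
The bilinear maps $T_\ep$ are uniformly bounded on $\HH$. The map $R_\ep$ collects the terms of degree at least three, multiplied by $\gamma\jk^{1/2}/3\ep^4$, so it is $O(\ep^2)$ on the ball together with its derivative. All these maps preserve evenness. On the other hand, \eqref{KP} can be written as
$$
Q=3K_0(Q^2),\qquad K_0(\xi)=\frac{\xi_1^2}{\xi_1^2+\xi_1^4+\xi_2^2}.
$$
Since $1/K_0\geq\max(1+\xi_1^2,2|\xi_2|)$, we have $0\leq K_0\leq1$ and $K_0\to0$ at infinity.

\begin{lemma}\label{K}
$\|K_\ep-K_0\|_{L^\infty}\leq C\ep^{2/3}$.
\end{lemma}

Proof: Note that $\ep^2/K_0=\ep^2+\beta k_2^2/k_1^2+\alpha k_1^2$. Let $t>0$ be small. In the region $|k|\leq t$, $|k_2|\leq t|k_1|$ we have
$$
\frac{k_2^2}{|k|^2}=(1+O(t))\frac{k_2^2}{k_1^2},\qquad r=(1+O(t))\alpha k_1^2,\qquad \jk=1+O(t).
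$$
All the terms of $m$ are nonnegative, so $K_\ep=(1+O(t))K_0$ there. Outside that region $m\geq ct^2\jk$ and $\ep^2/K_0\geq ct^2$, so both symbols are $O(\ep^2/t^2)$. Take $t=\ep^{2/3}$. q.e.d.

\begin{lemma}\label{T}
For each $f\in\HH$, the operators $K_\ep T_\ep(f,\cdot)$ converge in the operator norm of $\HH$ to $3K_0(f\,\cdot)$, and this limit is compact.
\end{lemma}

Proof: By lemma \ref{K} and the uniform bound for $T_\ep$, we may replace $K_\ep$ by $K_0$. With an error in operator norm which is uniformly small for large $R$, we may also cut $K_0$ and $\mathcal F_yf$ to the ball $|\xi|\leq R$. On the Fourier side we are left with the integral kernel
$$
\frac1{2\pi}K_0(\xi)\,\mathsf t_\ep(\xi-\tilde\xi,\tilde\xi)\,\mathcal F_yf(\xi-\tilde\xi),
$$
where $\mathsf t_\ep$ is the symbol of $T_\ep$. It is supported in $|\xi|\leq R$, $|\tilde\xi|\leq2R$, where the weight of $\HH$ is bounded above and below.

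Now $\mu(k)\leq C\ep(|\xi|+|\xi_2/\xi_1|)$. By \eqref{symb}, $\mathsf t_\ep$ is bounded on that support for small $\ep$ and tends to $3$ almost everywhere. Dominated convergence gives convergence of the kernels in $L^2(\R^4)$, that is, of the operators in Hilbert--Schmidt norm. Both statements follow. q.e.d.

\medskip

We use the following published result.

\begin{thm}[Liu and Wei {\cite[Theorem 1]{LW}}]
Let $f$ be a smooth solution in $\R^2$ of
$$
\partial_1^2(\partial_1^2f-f+6Qf)-\partial_2^2f=0
$$
which tends to zero at infinity. Then $f$ is a linear combination of $\partial_1Q$ and $\partial_2Q$.
\end{thm}

\underline{Proof of Theorem \ref{ex}:} The operator $\mathcal A=I-6K_0(Q\,\cdot)$ is a compact perturbation of the identity on $\HH_e$. An element of its kernel satisfies the hypotheses of the theorem just quoted, so it is both odd and even. Hence $\mathcal A$ is invertible.

Let $G_\ep(f)=f-K_\ep(T_\ep(f,f)+R_\ep(f))$. Lemmas \ref{K} and \ref{T} give
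$$
G_\ep(Q)\to0,\qquad \|dG_\ep(f)-\mathcal A\|\leq o(1)+C\|f-Q\|_\HH\quad\text{for }\|f-Q\|_\HH\leq1 .
$$
Therefore, for small $\ep$, the map $f\mapsto f-\mathcal A^{-1}G_\ep(f)$ is a contraction with constant $1/2$ of a fixed small ball of $\HH_e$ centered at $Q$. Its fixed point $f_\ep$ solves \eqref{fix}, and $\|f_\ep-Q\|_\HH\leq C\|G_\ep(Q)\|_\HH\to0$.

By proposition \ref{inv} the corresponding $\eta$ defines a solitary wave with decaying velocities. Since $\jk^{-3/2}f_\ep\to Q$ in $\HH$, we obtain \eqref{profile}, and the wave is nontrivial. Finally $dx=\alpha\sqrt\beta\,\ep^{-3}dy$ and $|k|\leq|\xi|$, so $\|\eta\|_{H^s}^2\leq C_s\ep$. q.e.d.

\section{Estimates for small waves}

Here we prove theorem \ref{bif}. By theorem \ref{ex}, every nondegenerate critical pair is a bifurcation point. The set of bifurcation points is closed, so by lemma \ref{param} it contains all critical pairs.

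For the converse, suppose that we have a sequence of nontrivial waves with $\|\eta\|_{H^6}\to0$, convergent currents, and $\lim\lambda_-\neq\sigma$. We shall reach a contradiction. The index of the sequence is omitted. The symbol $o(\cdot)$ refers to it, and constants do not depend on it. We write $\|\cdot\|$ for $L^2$ norms. Section 6 is used with $\varpi=\jk^{3/2}$, so that $\|\cdot\|_{3/2}$ and $\|\cdot\|_{1/2}$ are the norms of $H^3$ and $H^2$.

This time we choose the axes so that $Me_1=\lambda_+e_1$. With $k=|k|(\cos\theta,\sin\theta)$ and $\delta=\lambda_+-\sigma$,
$$
m=\delta-\beta\sin^2\theta+r .
$$
We distinguish two cases, and measure the wave differently in each:

Case A: $\lim\delta\neq0$. We put $X=\|\eta\|$.

Case B: $\delta\to0$. We put $X=\|\mu\hat\eta\|$. Here $\lim\lambda_-<\sigma$, so $\beta$ is bounded below.

\noindent In both cases $X>0$, because a wave with $\eta=0$ is trivial, and $\|\sin\theta\,\hat\eta\|\leq X$. We also define
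$$
Y^2=\int r|\hat\eta|^2,\qquad E=\sr\int_D|u|^2,\qquad E_3=\sr\int_D|u_3|^2,\qquad \Gamma=\sr\int_{\R^2}\eta\,q .
$$

\subsection{Products}

\begin{lemma}\label{prod}
The product of any two components of $\zeta$, $\nabla\zeta$, $\dot w$ is $o(X)$ in $\Z$. In case B, if $\eta=\eta_l+\eta_h$ is the splitting of the frequencies at $|k|=1$, then $\|\hat\eta_l\|_{L^1}\leq CX$ and $\|\eta_h\|\leq X$.
\end{lemma}

Proof: In case A the product is bounded by $C\|\eta\|_{H^3}^2\leq CX\|\eta\|_{H^6}$. In case B the bound for $\eta_h$ is clear. The one for $\eta_l$ follows from the Cauchy--Schwarz inequality, because
$$
\int_0^1\int_0^{2\pi}\frac{t\,d\theta\,dt}{(t+|\sin\theta|)^2}<\infty .
$$
A factor generated by $\eta_l$ has a Fourier transform which is bounded, together with its $z$ derivative, by $C|\hat\eta_l|$. By Young's inequality, multiplication by it has norm at most $CX$ on $\Z$. The product of two factors generated by $\eta_h$ is bounded by $C\|\eta_h\|_{H^3}^2\leq CX\|\eta\|_{H^6}$. q.e.d.

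\medskip

Since $w-\dot w=-(I+\PP B)^{-1}\PP(B\dot w)$, the lemma implies that
\begin{equation}\label{small}
B-\dot B,\quad B\dot w,\quad w-\dot w,\quad u\circ\Phi-\dot w\quad\text{are }o(X)\text{ in }\Z .
\end{equation}
Taking traces in \eqref{q}--\eqref{eq}, we get
\begin{equation}\label{msmall}
\|q\|+\|m\hat\eta\|=o(X).
\end{equation}

With $t=d|k|$, direct integration and $\sinh t\geq t$ give
\begin{equation}\label{ints}
\begin{split}
\frac d2\kappa(t)&\leq\frac d2\Big(\frac{\coth t}{t}-\frac1{\sinh^2t}\Big)=\int_{-d}^0\sh^2dz\leq\frac{C}{\jk},\\
\int_{-d}^0\Big(\frac{\ch^2}{|k|^2}+\sh^2\Big)dz&=\frac{\ch(k,0)}{|k|^2}=\frac1{d|k|^2}+d\kappa(t).
\end{split}
\end{equation}
By \eqref{wdot} and \eqref{r}, this shows that $\frac12Y^2\leq\sr\|\dot w_3\|^2\leq CY^2$. The Jacobian of $\Phi$ tends uniformly to one, so \eqref{small} yields
\begin{equation}\label{E3}
\tfrac25Y^2-o(X^2)\leq E_3\leq CY^2+o(X^2).
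\end{equation}

\subsection{Three more uses of Rellich's identity}

\begin{lemma}\label{three}
We have
\begin{gather}
E_3=\Gamma,\label{i1}\\
3E_3=\int m|\hat\eta|^2+o(X^2),\label{i2}\\
\beta\int\sin^2\theta\cos^2\theta\,|\hat\eta|^2\leq CY^2+o(X^2).\label{i3}
\end{gather}
\end{lemma}

Proof: In each layer let $J=\int\eta\,w'(\cdot,0)\,dx$. Using \eqref{orth}, $w=\PP w$ and $\partial_zw'=\nabla'w_3$, we find
\begin{equation}\label{en}
\int_D|u|^2=\int_\Sigma w\cdot(I+B)w=-\int_\Sigma w\cdot BU=-\int_\Sigma\partial_z(\zeta\,U\cdot w)=-U\cdot J .
\end{equation}
Multiply \eqref{ber} by $\eta$ and integrate in $x$. By \eqref{q} and \eqref{en}, the result is $E=\sigma\|\eta\|^2+\Gamma$. But \eqref{trace} says that $E=\sigma\|\eta\|^2+E_3$. This proves \eqref{i1}.

The third member of \eqref{en} is also
$$
\int_\Sigma w\cdot\dot w=\|\dot w\|^2-\int_\Sigma\dot w\cdot Bw=\|\dot w\|^2-\int_\Sigma\dot w\cdot\dot B\dot w+o(X^2).
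$$
Indeed, the discarded integrands are $B\dot w\cdot(w-\dot w)$ and $\dot w\cdot(B-\dot B)\dot w$, and each is a sum of products of two functions which are $o(X)$ in $L^2$. Now apply lemma \ref{rellich} in $\Sigma$ to $\dot w$, with zero current and $h=\zeta e_3$:
\begin{equation}\label{vert}
\int_\Sigma\dot w\cdot\dot B\dot w=\int_{z=0}\eta\,\big(|\dot w'|^2-|\dot w_3|^2\big)=2\int\eta\,q+o(X^2).
\end{equation}
The last error is estimated in the same way, using the traces of \eqref{small} and of the products in lemma \ref{prod}. By \eqref{ints}, $\sr\|\dot w\|^2=\int(m+\sigma)|\hat\eta|^2$. Hence
$$
\sigma\|\eta\|^2+E_3=E=\int(m+\sigma)|\hat\eta|^2-2\Gamma+o(X^2),
$$
and \eqref{i2} follows from \eqref{i1}.

To prove \eqref{i3}, take $h=\chi(|x|/R)(x_1,-x_2)$ in \eqref{two}. The gradient of $\phi(x,\eta(x))$ is $w'(\cdot,0)$, so two integrations by parts give
$$
\int_Du\cdot\omega=\int_{\R^2}\eta\,w'(\cdot,0)\cdot\omega\longrightarrow U_1J_1-U_2J_2\qquad\text{as }R\to\infty .
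$$
Eliminating $U_1J_1$ by means of \eqref{en}, we obtain
\begin{equation}\label{L}
\sr\Big[\int_D|u_2|^2+U_2J_2\Big]=-\tfrac12E_3\leq0 .
\end{equation}
By \eqref{wdot} and \eqref{ints},
$$
\sr\|\dot w_2\|^2=\int(\lambda_-+\beta\cos^2\theta)\sin^2\theta\,|\hat\eta|^2+O(Y^2).
$$
This quantity is $O(X^2+Y^2)$, so by \eqref{small} it differs from $\sr\int_D|u_2|^2$ by $o(X^2+Y^2)$.

In $J_2$ we write $w=\dot w+(w-\dot w)$. The Fourier transform of $(w-\dot w)'$ is parallel to $k$, so that part contributes at most $\|\sin\theta\,\hat\eta\|\,o(X)=o(X^2)$. The contribution of $\dot w$ to $\sr U_2J_2$ is
$$
-\sr\int U_2k_2\,(U\cdot k)\Big(\frac1{d|k|^2}+d\kappa(d|k|)\Big)|\hat\eta|^2
=-\lambda_-\int\sin^2\theta\,|\hat\eta|^2+O(Y^2).
$$
For the error we used \eqref{r} and $\sr(U_2k_2)^2/d=\lambda_-k_2^2\leq k\cdot Mk$. Substitution in \eqref{L} gives \eqref{i3}. q.e.d.

\subsection{The contradiction}

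Let $p=m^2+r+\beta\sin^2\theta\cos^2\theta$. We claim that eventually $p\geq c$ in case A and $p\geq c\mu^2$ in case B, for some $c>0$. We may assume $p\leq1$, and then $|m-r|\leq2\sqrt p$. Recall that
$$
m-r=\delta-\beta\sin^2\theta=\lambda_--\sigma+\beta\cos^2\theta .
$$
If $\sin^2\theta\geq1/2$, then $\beta\cos^2\theta\leq2p$, so $|\lambda_--\sigma|\leq4\sqrt p$ and $p\geq c$. If $\sin^2\theta\leq1/2$, then $\beta\sin^2\theta\leq2p$. In case A this gives $|\delta|\leq4\sqrt p$, so again $p\geq c$. In case B it gives $\sin^2\theta\leq Cp$, while \eqref{r} gives $\min(1,|k|^2)\leq Cr\leq Cp$. The claim is proved.

Integrating it against $|\hat\eta|^2$ and using \eqref{msmall} and \eqref{i3}, we get $X^2\leq CY^2+o(X^2)$. Together with \eqref{E3} and \eqref{i1}, this shows that eventually
\begin{equation}\label{chain}
0<X^2\leq CY^2,\qquad Y^2\leq C\Gamma .
\end{equation}
It is therefore enough to prove that $\Gamma=o(Y^2)$. In case A this follows from $\|\eta\|\,\|q\|=o(X^2)$.

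Consider case B. By \eqref{i2},
$$
\delta\|\eta\|^2=\beta\|\sin\theta\,\hat\eta\|^2+3E_3-Y^2+o(X^2).
$$
The lower bound in \eqref{E3} gives $3E_3-Y^2\geq\frac15Y^2-o(X^2)$. Using also the upper bound and \eqref{chain}, we find that eventually
\begin{equation}\label{delta}
0<\delta\|\eta\|^2\leq CY^2 .
\end{equation}

Let $\ell$ and $\tilde\ell$ be components of $\nabla\zeta$ or $\dot w$ at a fixed level $z$. By \eqref{long}, $\ell=\ell_0\eta+\ell_1$, where $\ell_0$ is a constant and $|\hat\ell_1|\leq C\mu\jk|\hat\eta|$; the same holds for $\tilde\ell$. Plancherel's theorem gives, uniformly in $z$,
\begin{equation}\label{quad}
\int\ell\tilde\ell\,dx=\ell_0\tilde\ell_0\|\eta\|^2+O(X\|\eta\|_{H^2})=\ell_0\tilde\ell_0\|\eta\|^2+o(X).
\end{equation}
Moreover $\ell_1$ and $\tilde\ell_1$ are $O(X)$ in $H^{-1}$, and at $z=0$ the products $\eta\tilde\ell$ and $\eta^2$ are $o(X)$ in $H^1$ by lemma \ref{prod}. Thus $\int\eta\ell\tilde\ell=\ell_0\tilde\ell_0\int\eta^3+o(X^2)$ at $z=0$. By \eqref{vert} it follows that $\Gamma=\frac{\gamma_1}{3}\int\eta^3+o(X^2)$. Writing $\eta^3=\eta^2\eta_l+\eta^2\eta_h$ and using lemma \ref{prod} once more, we conclude that
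\begin{equation}\label{cubic}
|\Gamma|\leq C|\gamma_1|\,\|\eta\|^2X+o(X^2).
\end{equation}

It remains to estimate $\gamma_1$, and here we adapt the argument of \cite{Gravejat}. Fix one wave of the sequence. We have $q\in L^1(\R^2)$ and $Bw\in L^1(\Sigma)$, so \eqref{Nj} and \eqref{Ptrace} show that $\widehat\NN$ is continuous for $k\neq0$. It must vanish at every zero $k_0\neq0$ of $m$. Otherwise \eqref{eq} would give $|\hat\eta(k)|\geq c/|k-k_0|$ near $k_0$, which is not square integrable.

Since $\delta>0>\delta-\beta$, the function $m$ changes sign on every small circle centered at the origin. Hence it has a sequence of zeros with $k\to0$ and $k/|k|\to n$, where $\beta n_2^2=\delta$. Along that sequence,
$$
2\pi\widehat{\NN^j}\longrightarrow\int_{\R^2}q-\frac{U\cdot n}{d}\int_\Sigma n\cdot Bw .
$$
By \eqref{small}, \eqref{long} and \eqref{quad},
$$
\int_{\R^2}q=\frac{|U_1|^2}{2d^2}\|\eta\|^2+o(X),\qquad \int_\Sigma Bw=-\frac{U_1}{d}\|\eta\|^2e_1+o(X).
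$$
The vanishing of $\widehat\NN$ therefore gives $|\gamma_1|\,\|\eta\|^2\leq C|n_2|\,\|\eta\|^2+o(X)$. By \eqref{delta}, $|n_2|\,\|\eta\|\leq CY$, and so $|\gamma_1|\,\|\eta\|^2=o(Y)$. Now \eqref{cubic} yields $\Gamma=o(Y^2)$, in contradiction with \eqref{chain}. This completes the proof of theorem \ref{bif}. q.e.d.

\section{Appendix}

We collect the elementary facts used in sections 6 and 7.

\begin{lemma}\label{A1}
Under \eqref{alg}, the elements of $\Z$ are bounded and continuous in $\overline\Sigma$ and tend to zero as $|x|\to\infty$. Moreover
\begin{gather*}
\sup_z\|F(\cdot,z)\|_{1/2}\leq C\|F\|_\Z,\qquad \|FG\|_\Z\leq C\|F\|_\Z\|G\|_\Z,\\
\|\zeta\|_\Z+\|\nabla\zeta\|_\Z\leq C\|\eta\|_{3/2}.
\end{gather*}
\end{lemma}

Proof: The first estimate follows by integrating in $k$, with the weight $\varpi^2$, the one-dimensional inequality
$$
\jk\sup_z|\hat F|^2\leq C\int_{-d}^0\big(\jk^2|\hat F|^2+|\partial_z\hat F|^2\big)dz .
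$$
By \eqref{alg}, $z\mapsto\hat F(\cdot,z)$ is continuous with values in $L^1$. This gives the boundedness, the continuity and the decay.

The norms depend only on the modulus of the Fourier transform, and $\langle k+l\rangle\leq\jk+\langle l\rangle$. Hence \eqref{alg} implies
$$
\|f_1f_2\|_1\leq C_0\big(\|f_1\|_1\|f_2\|_0+\|f_1\|_0\|f_2\|_1\big).
$$
The second estimate follows from this, Leibniz' rule and the first estimate. For the third one uses
$$
0\leq\sh\leq e^{|k|z},\qquad 0\leq\ch\leq C\jk e^{|k|z},\qquad \partial_z\ch=|k|^2\sh,
$$
and $\int_{-d}^0e^{2|k|z}dz\leq C/\jk$. q.e.d.

\begin{lemma}\label{A2}
The projection $\PP$ is bounded on $\Z^3$, with a bound independent of the weight, and \eqref{Ptrace} and \eqref{wdot} hold.
\end{lemma}

Proof: For $k\neq0$ we have $\widehat{\PP F}=(ikf,\partial_zf)$, where $f\in H^1(-d,0)$ is determined by
$$
\int_{-d}^0\big(|k|^2f\psi+\partial_zf\,\partial_z\psi\big)dz=\int_{-d}^0\big(-ik\cdot\hat F'\,\psi+\hat F_3\,\partial_z\psi\big)dz
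$$
for all $\psi\in H^1(-d,0)$. This is an orthogonal projection for each $k$, so it does not increase the part of the norm without $z$ derivatives. The $z$ derivatives are controlled by that part and by $\|F\|_\Z$, since
$$
\partial_z(ikf)=ik\,\partial_zf,\qquad \partial_z^2f=|k|^2f+ik\cdot\hat F'+\partial_z\hat F_3 .
$$
For $\psi=\ch/|k|^2$ we have $\partial_z\psi=\sh$, and the left side above equals $f(0)$. This gives \eqref{Ptrace}. For $F=-BU$ the right side is
$$
i(U\cdot k)\hat\eta\int_{-d}^0\partial_z(\sh\psi)\,dz=i(U\cdot k)\hat\eta\,\psi(0).
$$
Hence $f=i(U\cdot k)\hat\eta\,\ch/|k|^2$, which is \eqref{wdot}. q.e.d.

\begin{lemma}\label{A3}
The space $\HH$ is an algebra, $\|e^{|\xi|}\mathcal F_yf\|_{L^1}\leq C\|f\|_\HH$, and $Q\in\HH_e$.
\end{lemma}

Proof: The $L^1$ bound is the Cauchy--Schwarz inequality. The algebra property then follows from Young's inequality and
$$
\langle\xi+\tilde\xi\rangle^2e^{|\xi+\tilde\xi|}\leq2\big(\langle\xi\rangle^2+\langle\tilde\xi\rangle^2\big)e^{|\xi|}e^{|\tilde\xi|}.
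$$
For $t\in\R^2$ with $|t|\leq3/2$, the real part of $3+(y+it)\cdot(y+it)$ is at least $|y|^2+3/4$. So $Q$ extends holomorphically to that tube, with $|Q(y+it)|\leq C\langle y\rangle^{-2}$. By the Paley--Wiener theorem, $\exp(\frac32\max_i|\xi_i|)\,\mathcal F_yQ\in L^2$. Since $\max_i|\xi_i|\geq|\xi|/\sqrt2$ and $3/2>\sqrt2$, we conclude that $Q\in\HH$. It is clearly even. q.e.d.

\end{document}
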